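\documentclass[11pt]{article}
\usepackage[margin=1in]{geometry}
\usepackage{amsmath,amssymb,amsthm,stmaryrd,enumerate}

\newtheorem{thm}{Theorem}[section]
\newtheorem{prop}[thm]{Proposition}
\newtheorem{lemma}[thm]{Lemma}
\newtheorem{cor}[thm]{Corollary}
\theoremstyle{definition}
\newtheorem{assump}[thm]{Assumption}
\newtheorem{defi}[thm]{Definition}
\newtheorem*{defi*}{Definition}
\numberwithin{equation}{section}

\newcommand{\R}{\mathbb R}
\newcommand{\cH}{\mathcal H}
\newcommand{\cE}{\mathcal E}
\newcommand{\cB}{\mathcal B}
\newcommand{\bB}{\mathbf B}
\newcommand{\bC}{\mathbf C}
\newcommand{\bD}{\mathbf D}
\newcommand{\bE}{\mathbf E}
\newcommand{\bG}{\mathbf G}
\newcommand{\bH}{\mathbf H}
\newcommand{\bI}{\mathbf I}
\newcommand{\bM}{\mathbf M}
\newcommand{\be}{\mathbf e}
\newcommand{\sL}{\mathsf L}
\newcommand{\F}{\mathbb F}
\newcommand{\Gam}{\boldsymbol\Gamma}
\newcommand{\Dev}{\boldsymbol\Delta}
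\newcommand{\spt}{\operatorname{spt}}
\newcommand{\dv}{\operatorname{div}}
\newcommand{\Sing}{\operatorname{Sing}_{\mathrm i}}
\newcommand{\res}{\mathbin{\llcorner}}
\newcommand{\cur}[1]{\llbracket #1\rrbracket}

\title{\bf Interior regularity of area minimizing currents\\ within a Hilbert manifold}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
We prove that the interior singular set of an area minimizing integral $m$-current in a smooth Riemannian manifold modelled on a separable Hilbert space has Hausdorff dimension at most $m-2$. This extends Almgren's theorem to infinite codimension, where the regular set was only known to be dense, even in a flat ambient space. The proof uses no center manifold. In finite dimension it is a short proof of Almgren's theorem for smooth metrics.
\end{abstract}

\tableofcontents

\section{Introduction}

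Fix $m\ge2$ and a smooth Riemannian manifold $(\Sigma,G)$ modelled on a separable Hilbert space $\cH$, whose dimension may be infinite. As usual, $G$ is required to induce the topology of the tangent spaces. Integral currents in $\Sigma$ are those of Ambrosio and Kirchheim \cite{AK}, for the distance defined by $G$, and $\bM_G$ is their mass. Two definitions are needed for the main theorem.

\begin{defi*}
Let $T$ be an integral $m$-current in $\Sigma$. A point of $\spt T\setminus\spt\partial T$ is \emph{regular} if, in some neighborhood of it, $\spt T$ is a smooth embedded $m$-dimensional submanifold. The other points of $\spt T\setminus\spt\partial T$ form the \emph{interior singular set} $\Sing(T)$.
\end{defi*}

\begin{defi*}
$T$ is \emph{area minimizing} if every point outside $\spt\partial T$ has a neighborhood $U$ such that $\bM_G(T)\le\bM_G(T+R)$ for all integral $m$-cycles $R$ supported in $U$.
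\end{defi*}

\begin{thm}\label{T:main}
If $T$ is an area minimizing integral $m$-current in $\Sigma$, then
\[
\dim\Sing(T)\le m-2,
\]
where $\dim$ is the Hausdorff dimension.
\end{thm}

Two special cases motivate the question.

\begin{cor}\label{C:main}
The interior singular set has dimension at most $m-2$ for
\begin{enumerate}[\upshape(i)]
\item every $m$-dimensional solution of the Plateau problem in a separable Hilbert space;
\item every area minimizing integral $m$-current in a quotient of an open subset of the unit sphere of a separable Hilbert space by a free, properly discontinuous isometric action.
\end{enumerate}
\end{cor}

Solutions as in (i) were constructed in \cite{AK}. Quotients as in (ii) are the ambient spaces of the spherical Plateau problem; see Song \cite{Song}. The bound cannot be lowered, as the complex curve $\{z^2=w^3\}$ and its products with Euclidean spaces show.

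For submanifolds $\Sigma$ of $\R^{m+n}$ the theorem is due to Almgren \cite{Alm}, who took $\Sigma$ of class $C^5$. De Lellis and Spadaro \cite{DS1,DS2,DS3,DS4,DS5} gave a new proof for $C^{3,\alpha}$ submanifolds, and Nardulli and Resende \cite{NR} reached $C^{2,\alpha}$. These proofs need a finite-dimensional Euclidean space around $\Sigma$, and their constants depend on its dimension. In a Hilbert space, Ambrosio, De Lellis and Schmidt \cite{ADS} proved that the regular set is dense, and De Pauw and Z\"ust \cite{DZ} did so for almost minimizing chains with more general coefficients. The analogue of Almgren's theorem was left open. To our knowledge it was not even known that the singular set has zero $m$-dimensional measure. We do not try to optimize the smoothness of $G$, so Theorem \ref{T:main} does not contain the result of \cite{NR}.

\subsection*{General framework}

In the scheme of Almgren and of De Lellis and Spadaro, one approximates $T$ by a multivalued graph with superlinear errors. One removes the average of the sheets by means of a center manifold, and uses a frequency function to produce a nontrivial blow-up. A large singular set survives in the blow-up and contradicts the regularity theory of the linear problem.

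Three parts of this scheme depend on the codimension. The superlinear estimate uses retractions onto an embedded copy of the space of $Q$-points of $\R^n$. The center manifold is built on that estimate. Finally, the blow-up uses compactness and regularity theorems for $Q$-valued maps into $\R^n$.

\subsection*{What is new in this work}

We replace these three parts. In Section \ref{S:higher} we prove a reverse H\"older inequality for the tilt of $T$ relative to a minimal graph, with constants independent of the codimension. Its proof is a comparison argument which takes place in a subspace of dimension at most $m+2Q$.

In Section \ref{S:center} we correct a minimal graph so that it agrees with the average of the sheets up to a superlinear error. One such graph controls the frequency on a whole range of scales. In Section \ref{S:freq} we concatenate these ranges and show that a point at which $T$ is approximated to infinite order by minimal graphs is regular.

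In Section \ref{S:blowup} we show that a singular set of dimension larger than $m-2$ would contain such a point. There we pass to the limit only in the Gram matrix of the height and its derivatives, which is a finite-dimensional object.

Several ideas come from elsewhere. Approximation by minimal graphs in place of a center manifold was used by Brena, De Lellis and Franceschini \cite{BDF}. Krummel and Wickramasekera \cite{KW} use a frequency function relative to a plane, and Brena and Decio \cite{BD} prove unique continuation relative to a fixed minimal surface. The preprints \cite{OA} bound the singular set of stationary integral varifolds in Euclidean space; as we recall it, their method also combines fitted minimal graphs with a frequency function. We use no result from these works. Higher integrability from quasi-minimality goes back to Giaquinta and Giusti \cite{GG}, and our frequency function has the weights of Garofalo--Lin \cite{GL} and Kukavica \cite{Ku}.

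\section{Preliminaries}\label{S:prelim}

The theorem is local, and a minimizer in $\Sigma$ remains one in $\Sigma\times\ell^2$. We may therefore assume that $\dim\cH=\infty$, and that $\Sigma$ is a ball of $\cH$ on which $|G-I|\le10^{-3}$ and seven derivatives of $G$ are bounded. We also assume that $T$ has no boundary in $\Sigma$ and is minimizing with respect to all cycles supported there.

Balls of $\cH$ are denoted by $\bB_r(q)$. The mass $\bM$, the measure $\|S\|$ and the unit orienting $m$-vector $\vec S$ of a current refer to the Hilbert norm. Given an orthogonal splitting $\cH=\R^m\times Y$, we write points as $(x,y)$, balls of $\R^m$ as $B_r(x)$, and $\bC_r=B_r\times Y$, where $B_r=B_r(0)$. ``Over $A$'' means ``in $A\times Y$''. Let $\vec\pi$ orient $\R^m$, and put
\[
J=\langle dx,\vec S\rangle,\qquad \be=1-J=\tfrac12|\vec S-\vec\pi|^2,\qquad
\bE(S,A)=\int_{A\times Y}\be\,d\|S\| .
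\]
The total excess is $\bE(S)=\bM(S)-S(dx)$.

\subsection{Monotonicity and compactness}

Let $\Theta(q,r)$ be the $G$-mass of $T$ in the geodesic ball of center $q$ and radius $r$, divided by $\omega_mr^m$.

\begin{lemma}\label{L:mono}
The following hold locally, for $q\in\spt T$ and small $r$.
\begin{enumerate}[\upshape(i)]
\item $e^{Cr}\Theta(q,r)$ is nondecreasing, and its limit $\Theta(q)$ at $r=0$ is at least $1$. Hence $cr^m\le\|T\|(\bB_r(q))\le Cr^m$, and $\spt T$ is locally compact and locally doubling.
\item If $f\ge0$ is $C^2$ and the trace of its $G$-Hessian on every $m$-plane is at least $-Cf$, then $f(q)\le Cr^{-m}\int_{\bB_r(q)}f\,d\|T\|$.
\end{enumerate}
\end{lemma}

These are the monotonicity formula and the mean value inequality. Their proofs \cite[\S17]{Sim} test the first variation with radial fields and only involve traces on $m$-planes, so they apply unchanged; see also \cite{ADS}.

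\begin{lemma}\label{L:compact}
Let $q_k\to q$ in $\spt T$ and $r_k\to0$, and normalize the scalar product so that $G(q)=I$. After composition with suitable orthogonal maps, a subsequence of the dilations of $T$ by $1/r_k$ about $q_k$ converges to a mass minimizing current in $\cH$. The mass measures converge, and the supports converge locally in the Hausdorff distance.
\end{lemma}

\begin{proof}
By Lemma \ref{L:mono} there are integers $n(l)$ and points $p_{k,i}$ in the $k$-th support such that the first $n(l)$ of them are $1/l$-dense in the part of that support in $\bB_l$. This holds for $l\le l_k$, where $l_k\to\infty$. Fix an orthonormal basis $(e_i)$ and rotate so that $p_{k,i}\in\operatorname{span}(e_1,\dots,e_i)$. The union of the supports is then locally totally bounded. The compactness and closure theorems of \cite{AK} give an integral limit, and the convergence is locally flat \cite{Wen}. The usual cut and paste argument \cite[\S34]{Sim} gives minimality and convergence of the masses. Convergence of the supports follows from the lower mass bound.
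\end{proof}

\subsection{Slices}

Let $\Omega\subset\R^m$ be bounded, open and convex. Let $S$ be an integer rectifiable current of finite mass and bounded support, with no boundary over $\Omega$, whose projection to $\Omega$ is $Q\cur\Omega$. Its slices $S_x$ are integer $0$-currents in $Y$, and
\[
x_\#(\psi J\|S\|)=S_x(\psi)\,dx .
\]
For a $0$-current $P$ of total multiplicity zero, put $\F(P)=\sup\{P(\psi):\operatorname{Lip}\psi\le1\}$. We write $\nabla^S$ for the tangential gradient, so that $|\nabla^Sy|\le C\sqrt{\be}$.

\begin{lemma}\label{L:slices}
\begin{enumerate}[\upshape(i)]
\item Outside a set of measure at most $\bE(S,\Omega)$, the slice $S_x$ is a sum of $Q$ Dirac masses.
\item For Lipschitz $\psi$, the function $x\mapsto S_x(\psi)$ is in $BV$, and its derivative is bounded by $C\,x_\#(|\nabla^S\psi|\,\|S\|)$.
\item For Lipschitz $v:\Omega\times Y\to Y$,
\[
\int_\Omega\int_\Omega\F(v_\#S_x-v_\#S_{x'})\,dx\,dx'\le C_\Omega\int_{\Omega\times Y}|\nabla^Sv|\,d\|S\| .
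\]
\end{enumerate}
\end{lemma}

\begin{proof}
For (i), note that $\int_\Omega\bM(S_x)\,dx\le Q|\Omega|+\bE(S,\Omega)$. Statement (ii) is the Jerrard--Soner estimate \cite[\S7]{AK}, obtained by testing $\partial S=0$ with $\psi$ times a horizontal $(m-1)$-form. For (iii), apply (ii) to $\psi\circ v$, with $\psi$ in a countable dense family of $1$-Lipschitz functions. The difference between $S_x(\psi\circ v)$ and its mean is bounded a.e.\ by the Riesz potential of $x_\#(|\nabla^Sv|\,\|S\|)$, which does not depend on $\psi$. Take the supremum and integrate.
\end{proof}

We use the following published facts only for spaces $V$ of dimension at most $2Q$. Here $(\mathcal A_Q(V),\mathcal G)$ is the space of $Q$-points and $\bG_f$ is the current carried by the graph of $f$.

\begin{enumerate}[(F1)]
\item If $S$ is as above in $B_4\times V$ and $\bE(S,B_4)$ is small, there are $f:B_3\to\mathcal A_Q(V)$ and $K\subset B_3$ with $\operatorname{Lip}f\le C$, $|B_3\setminus K|\le C\bE(S,B_4)$ and $\bG_f=S$ over $K$. Minimality is not required \cite[\S3]{DS3}.
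\item For Lipschitz $f$, the current $\bG_f$ has no boundary over the interior of the domain, and $\bE(\bG_f,A)$ is comparable to $\int_A|Df|^2$, with constants depending on an upper bound for $\operatorname{Lip}f$ \cite{DS2}.
\item There are a bi-Lipschitz embedding $\boldsymbol\xi$ of $\mathcal A_Q(V)$ in a Euclidean space and a Lipschitz retraction $\boldsymbol\rho$ onto its image \cite[Theorem 2.1]{DS1}.
\end{enumerate}

\subsection{Minimal graphs}

Let $\mathcal U=\{|x|<2,\ |y|<2\}$. We call a map $\varphi$ from a ball of $\R^m$ to $Y$ \emph{minimal} if its graph is minimal for $G$. We write $\cB_\varphi$ for the second variation of area at $\varphi$, as a bilinear form on $Y$-valued maps.

\begin{lemma}\label{L:graphs}
Suppose that $\|G-I\|_{C^7(\mathcal U)}\le\kappa$, with $\kappa$ small.
\begin{enumerate}[\upshape(i)]
\item If $\psi$ is small in $C^{3,1/2}(\bar B_1)$, there is a unique small minimal $\varphi$ with the boundary values of $\psi$. It satisfies $\|\varphi\|_{C^{3,1/2}}\le C(\kappa+\|\psi\|_{C^{3,1/2}})$ and is a Lipschitz function of $\psi$ in this norm.
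\item Two such maps satisfy $\|\varphi-\varphi'\|_{C^{3,1/2}(B_{1-\delta})}\le C\delta^{-C}\|\varphi-\varphi'\|_{L^1(B_1)}$.
\item For bounded $f$ there is $\eta$, vanishing on $\partial B_1$, with $\|\eta\|_{C^1}\le C\|f\|_\infty$ and $\cB_\varphi(v,\eta)=\int v\cdot f$ for all $C^1$ maps $v$ vanishing on $\partial B_1$.
\item A minimal map which is small in $C^{1,1/2}(B_1)$ is smooth, and its $C^{3,1/2}(B_{1-\delta})$ norm is at most $C_\delta(\kappa+\|\varphi\|_{C^{1,1/2}})$.
\end{enumerate}
\end{lemma}

\begin{proof}
A H\"older norm of a $Y$-valued map $u$ is comparable to the supremum of the norms of $u\cdot e$ over unit vectors $e$. Hence the Schauder estimates for the Laplacian \cite[Chapters 6 and 8]{GT} hold for $Y$-valued maps, with constants independent of $Y$. The minimal surface system and its linearization are small perturbations of the Laplacian. Thus (i) and (iii) follow by contraction, in $C^{3,1/2}$ and $C^{1,1/2}$ respectively. Statements (ii) and (iv) follow from the interior estimates, interpolation and difference quotients.
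\end{proof}

By scaling, the lemma holds on $B_r$, $r\le1$, with constants $Cr^{-C}$.

\section{Higher integrability of the excess along a minimal graph}\label{S:higher}

\begin{assump}\label{A:main}
We have $\|G-I\|_{C^7(\mathcal U)}\le\kappa$. The current $T$ is minimizing in $\mathcal U$, has no boundary there, and has mass at most $M_0$. For some $r\le1$, its support over $B_r$ lies in $\{|y|\le\kappa\}$ and $x_\#(T\res\bC_r)=Q\cur{B_r}$, with $Q\ge1$. The map $\varphi:\bar B_r\to Y$ is minimal, $\|\varphi\|_{C^{3,1/2}}\le\kappa$, and
\[
\int_{\bC_r}|y-\varphi(x)|^2\,d\|T\|\le\cE,\qquad \cE^{c_0}\le\delta\le r/10 .
\]
\end{assump}

\begin{assump}[Hierarchy of the parameters]\label{A:par}
Constants depend only on $m$ and $M_0$, and $\kappa$ is smaller than such a constant. The exponent $p\in(2,3]$ comes from Gehring's lemma below, and $\gamma=\min\{(p-2)/4,1/100\}$. Next, $c_0<\min\{1/(m+2),1/20\}$ is so small that each of the finitely many factors $\delta^{-C}$ below is at most $\cE^{-\gamma/2}$. Finally, $\cE$ is sufficiently small.
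\end{assump}

Replacing $\delta$ by a fixed fraction of itself affects none of the arguments.

\subsection{The normal chart}

Let $N(x)$ be the restriction to $Y$ of the $G$-orthogonal projection onto the normal space of the graph at $(x,\varphi(x))$. Put
\[
\nu=N(N^*GN)^{-1/2},\qquad \Phi(x,y)=(x,\varphi(x))+\nu(x)y,\qquad \tilde G=\Phi^*G .
\]
The map $\Phi$ is $C\kappa$-close to the identity in $C^2$. On $\{y=0\}$ we have $\tilde G=\mathsf g(x)\oplus I$. The derivatives $D_x^iD_y^j(\tilde G-I)$ with $i\le1$, $j\le4$ are $O(\kappa)$.

By the lower mass bound, the support of $T$ over $B_{r-\delta/8}$ is within $C\cE^{1/(m+2)}\ll\delta$ of the graph. So $S=\Phi^{-1}_\#T$ is defined over $B_{r-\delta/4}$, has no boundary there, and projects with multiplicity $Q$. Whenever we speak of $S$, the coordinates are those of the chart. The coordinate $y$ of the chart equals the old $y-\varphi(x)$ up to $O(\kappa|y|)$, and the two coordinates $x$ differ by $O(\kappa|y|)$.

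The form $\sqrt{\det\mathsf g(x)}\,dx$ is exact. Therefore $S$ minimizes the integral of
\[
\mathcal L=|\vec S|_{\tilde G}-\sqrt{\det\mathsf g}\,J .
\]
Call a point \emph{good} if the tangent plane is the positively oriented graph of a linear map $L:\R^m\to Y$ with $|L|\le1$, and \emph{bad} otherwise. At bad points $\be\ge c$. At good points $\mathcal L=JF(x,y,L)$.

The function $F$ vanishes at $(x,0,0)$. So does $D_LF$, by orthogonality, and then so does $D_yF$, because $\varphi$ is minimal. Consequently, with $a=\sqrt{\det\mathsf g}\,\mathsf g^{-1}$ and suitable operators $b_i(x),d(x)$ on $Y$,
\begin{equation}\label{E:F}
F=\tfrac12a^{ij}\sL_i\cdot\sL_j+\tfrac12\,d(x)y\cdot y+R,\qquad \sL_i=L_i+b_i(x)y .
\end{equation}
Here $a-I$, $b$ and $d$ are $O(\kappa)$ in $C^1$, and
\[
|R|+|D_xR|+(|y|+|L|)|D_{y,L}R|\le C(|y|+|L|)^3 .
\]
Taylor's formula at good points, and the trivial bound at bad ones, also give
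\begin{equation}\label{E:Le}
|\mathcal L-\be|\le C\kappa(\be+|y|^2).
\end{equation}

\begin{prop}[Superlinear estimate]\label{P:higher}
Under Assumptions \ref{A:main} and \ref{A:par}, let $h$ be the supremum of $|y|$ on the support of $S$ over $B_{r-\delta/2}$. Then
\[
h^2+\bE(S,B_{r-\delta})\le C\delta^{-C}\cE,\qquad
\int_{\bC_{r-\delta}}(|y|^3+\be^{p/2})\,d\|S\|\le\cE^{1+\gamma}.
\]
In particular the bad points over $B_{r-\delta}$ have mass at most $C\cE^{1+\gamma}$.
\end{prop}

\subsection{A gluing lemma}

Let $P$ be an orthogonal projection of $Y$, let $0\le\chi(x)\le1$ be smooth, and put $\Psi(x,y)=(x,y-\chi(x)Py)$. Then
\begin{equation}\label{E:deform}
\bE(\Psi_\#S,A)\le C\int_{A\times Y}\bigl(\be+|D\chi|^2|Py|^2\bigr)\,d\|S\| .
\end{equation}
Indeed, $D\Psi$ is a contraction plus a map of rank one. The image of $\vec S$ has horizontal component $J$, and the rest has norm at most $t=\sqrt{2\be}+C|D\chi||Py|$. Finally $\sqrt{J^2+t^2}-J\le C(\be+t^2)$, as one sees by treating $J\ge\frac12$ and $J<\frac12$ separately.

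\begin{lemma}[Gluing]\label{L:glue}
Let $\varepsilon_k\to0$. Let $S_k$ be currents as in Lemma \ref{L:slices}, with $\Omega=B_4$, supported in $\{|y|\le4\}$, and with $\bE(S_k,B_4)\le C\varepsilon_k$. Assume that $\|S_k\|(\bB_\rho(q))\ge c\rho^m$ for $q\in\spt S_k\cap\bC_3$ and $\rho\le c$.

Let $u_k,u_k':B_4\to\mathcal A_Q(V_k)$, where $V_k\subset Y$ has dimension at most $2Q$. Assume that these maps have Lipschitz constants at most $C\sqrt{\varepsilon_k}$, agree outside $B_1$, and that
\[
\int_{B_4}\F\bigl((S_k)_x-u_k(x)\bigr)\,dx=o(\sqrt{\varepsilon_k}).
\]
Then there are $\rho_k\in[1,2]$ and integral currents $S_k'$ such that
\[
\partial S_k'=\partial(S_k\res\bC_{\rho_k}),\qquad
\bE(S_k')\le\bE(\bG_{u_k'},B_{\rho_k})+o(\varepsilon_k).
\]
\end{lemma}

\begin{proof}
We drop the index $k$, and let $P$ be the projection onto $V^\perp$.

\emph{Step 1: the component orthogonal to $V$.} The function $|Py|$ is $1$-Lipschitz and vanishes on $V$, so $\int|S_x(|Py|)|\,dx=o(\sqrt\varepsilon)$. Since $1=J+\be$, we get $\int|Py|\,d\|S\|\to0$. By the lower mass bound, $|Py|\to0$ uniformly on $\spt S\cap\bC_3$. Put
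\[
X=\varepsilon^{-1}\int_{\bC_3}|Py|^2\,d\|S\|,\qquad \phi(x)=\varepsilon^{-1}S_x(|Py|^2).
\]
Then $X=\int_{B_3}\phi+o(1)$. By Lemma \ref{L:slices}, $\phi\to0$ in measure and $|D\phi|(B_3)\le C\sqrt X$. The Sobolev--Poincar\'e inequality gives $\|\phi\|_{L^{m/(m-1)}(B_3)}\le C\sqrt X+o(1)$. Hence $X$ is bounded, so $\phi$ is bounded in $L^{m/(m-1)}$, and therefore $\phi\to0$ in $L^1$. We conclude that $X\to0$.

\emph{Step 2: approximation in $V$.} Let $\hat S$ be the projection of $S$ to $\R^m\times V$. Projection does not increase the excess. By (F1) and (F2) there is a uniformly Lipschitz $f$ with
\[
\int_{B_3}|Df|^2+\bM\bigl((\hat S-\bG_f)\res\bC_3\bigr)\le C\varepsilon .
\]
Outside a set of measure $C\varepsilon$ we have $\mathcal G(f(x),u(x))\le\F(S_x-u(x))$. Thus $\varepsilon^{-1/2}\mathcal G(f,u)$ tends to zero in measure, and its gradient is bounded in $L^2$. It follows that $\int_{B_3}\mathcal G(f,u)^2=o(\varepsilon)$. By the Lipschitz bound, also $\mathcal G(f,u)\to0$ uniformly.

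\emph{Step 3: the competitor.} Fix a small $\beta>0$. Choose an annulus $A=B_\rho\setminus B_{\rho-3\beta}\subset B_2\setminus B_1$ such that $S\res\bC_\rho$ is integral and
\[
\bE(S,A)+\int_A|Df|^2\le C\beta\varepsilon .
\]
Take $\Psi$ as in \eqref{E:deform}, with $\chi=0$ near $\partial B_\rho$ and $\chi=1$ on $B_{\rho-\beta}$. By Step 1, $\bE(\Psi_\#S,A)\le C\beta\varepsilon+o(\varepsilon)$. Take a cutoff $\chi'$ equal to $1$ on $B_{\rho-3\beta}$ and to $0$ outside $B_{\rho-2\beta}$, and put
\[
f'=\boldsymbol\xi^{-1}\boldsymbol\rho\bigl(\chi'\boldsymbol\xi(u')+(1-\chi')\boldsymbol\xi(f)\bigr).
\]
By Step 2, for large $k$ this map has bounded Lipschitz constant and $\int_A|Df'|^2\le C\beta\varepsilon+o(\varepsilon)$.

For some $\rho'\in(\rho-2\beta,\rho-\beta)$, the cycle $\partial((\hat S-\bG_f)\res\bC_{\rho'})$ has mass at most $C\varepsilon/\beta$. By the isoperimetric inequality it bounds a current $R$ of mass at most $C(\varepsilon/\beta)^{m/(m-1)}=o(\varepsilon)$. The current
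\[
S'=(\Psi_\#S)\res(\bC_\rho\setminus\bC_{\rho'})+\bG_{f'}\res\bC_{\rho'}+R
\]
has the required boundary, and $\bE(S')\le\bE(\bG_{u'},B_\rho)+C\beta\varepsilon+o(\varepsilon)$. Let $\beta\to0$ slowly with $k$.
\end{proof}

\subsection{Proof of the superlinear estimate}

\begin{proof}[Proof of Proposition \ref{P:higher}]
\emph{Step 1: height.} The trace of the $\tilde G$-Hessian of $|y|^2$ on a plane $\Pi$ is
\[
2\operatorname{tr}_\Pi|dy|^2-2y\cdot\operatorname{tr}_\Pi\Gamma^Y,
\]
where $\Gamma^Y$ collects the vertical Christoffel symbols. If $t$ is the distance of $\Pi$ from $\R^m$, the first term is at least $ct^2$. At $y=0$, $t=0$, the vector $\operatorname{tr}_\Pi\Gamma^Y$ is the mean curvature of the graph, which vanishes. So this vector is $O(|y|+t)$, and the trace of the Hessian is at least $-C|y|^2$. Lemma \ref{L:mono}(ii) gives
\begin{equation}\label{E:mean}
|y(q)|^2\le C\rho^{-m}\int_{\bB_\rho(q)}|y|^2\,d\|S\|\qquad(q\in\spt S)
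\end{equation}
for balls in the chart. In particular $h^2\le C\delta^{-m}\cE$.

\emph{Step 2: quasi-minimality.} Let $S_0$ be an integral current obtained by restricting $S$ to a subset of $\bC_{r-\delta/2}$. We claim that every integral $S'$ with $\partial S'=\partial S_0$ satisfies
\begin{equation}\label{E:QM}
\bE(S_0)\le(1+C\kappa)\bE(S')+C\kappa h^2\bM(S_0).
\end{equation}
The nearest point projection onto the convex set $\{|x|\le r-\delta/2,\ |y|\le h\}$ fixes $S_0$ and does not increase $\bM(S')$. The number $S'(dx)$ is determined by the boundary. We may thus assume that $S'$ lies in this set. Now use minimality, \eqref{E:Le}, and $\bM(S')\le\bE(S')+\bM(S_0)$. Notice that \eqref{E:QM} is preserved by dilations, with the same number $\kappa h^2$.

Apply \eqref{E:QM} to $S_0=S\res\bC_{\rho'}$ and $S'=\Psi_\#S_0$, with $P=I$, $\chi=1$ on $B_\rho$ and $\chi=0$ near $\partial B_{\rho'}$. By \eqref{E:deform} and hole filling, for some $\vartheta<1$,
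\[
\bE(S,B_\rho)\le\vartheta\,\bE(S,B_{\rho'})+Ch^2(\rho'-\rho)^{-2}.
\]
The standard iteration gives $\bE(S,B_{r-3\delta/4})\le Ch^2\delta^{-2}$.

\emph{Step 3: a reverse H\"older inequality.} Write $[f]_{\bB}$ for the mean of $f$ over a ball $\bB$ with respect to $\|S\|$. We claim that for each $\vartheta>0$ there is $C_\vartheta$ such that
\begin{equation}\label{E:RH}
[\be]_{\bB}\le\vartheta[\be]_{10\bB}+C_\vartheta[\sqrt\be+h]_{10\bB}^2
\end{equation}
whenever $\bB$ is centered on $\spt S$ and $10\bB\subset\bC_{r-\delta/2}$.

Otherwise there is a sequence of counterexamples. Translate and dilate so that $\bB=\bB_1$, and let $\varepsilon=[\be]_{\bB_{10}}$. Then
\[
[\be]_{\bB_1}\ge\vartheta\varepsilon,\qquad \int_{\bB_{10}}\sqrt\be\,d\|S\|=o(\sqrt\varepsilon),\qquad h^2=o(\varepsilon).
\]
Since $\be\le2$, the second relation forces $\varepsilon\to0$.

We first find a gap in the support. Divide $\{2<|y|<3\}$ into $n$ shells of equal width. Suppose that the support over $B_4$ meets the middle third of one of them. By the coarea formula, we can cut $S\res\bC_5$ at two levels of $|y|$, in the outer sixths of this shell, along slices of mass $o(1)$. The piece between them projects to an integer valued function on $B_5$ with variation $o(1)$. Its integral is the mass of the piece up to $o(1)$, hence at least $cn^{-m}$. By the Poincar\'e inequality this function is $L^1$-close to a positive integer, so the piece has mass at least $|B_5|/2$. For $n$ large and fixed, the upper mass bound prevents this from happening in every shell.

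So, for some $t\in(2,3)$, the support over $B_4$ avoids $\{||y|-t|<c\}$. The current $S^*=S\res\{|x|<4,\ |y|<t\}$ has no boundary over $B_4$. It projects with a positive bounded multiplicity, which is constant along a subsequence. By Lemma \ref{L:slices}(i) and (iii), there is a slice $S^*_{x'}$ which is a sum of Dirac masses and satisfies
\[
\int_{B_4}\F(S^*_x-S^*_{x'})\,dx=o(\sqrt\varepsilon).
\]
Apply Lemma \ref{L:glue} with $u=u'$ equal to this constant. Together with \eqref{E:QM} it gives $\bE(S^*,B_1)=o(\varepsilon)$. This contradiction proves \eqref{E:RH}.

\emph{Step 4: conclusion.} Fix a ball $\bB^0$ centered on the support and contained in $\bC_{r-\delta/2}$. Let $X$ be the supremum of $\rho^m\int_{\bB_\rho(q)}\be\,d\|S\|$ over $q\in\spt S$ with $\bB_{2\rho}(q)\subset\bB^0$. Cover the support in $\bB_\rho(q)$ by boundedly many balls of radius $\rho/100$, and apply \eqref{E:RH} to each. This gives
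\[
X\le C\vartheta X+C_\vartheta'\Bigl(\int_{\bB^0}(\sqrt\be+h)\,d\|S\|\Bigr)^2 .
\]
Taking $\vartheta$ small, we find that $f=\sqrt\be+h$ satisfies $[f^2]_{\bB}\le C[f]^2_{2\bB}$.

Gehring's lemma for doubling measures \cite[Theorem 3.22]{BB}, whose proof is local, gives $p>2$ with $[f^p]_{\bB}\le C[f^2]_{C\bB}^{p/2}$. Cover the support over $B_{r-\delta}$ by balls of radius $c\delta$. The integral in the statement is then at most $C\delta^{-C}\cE^{p/2}\le\cE^{1+\gamma}$.
\end{proof}

\section{Centering the minimal graph}\label{S:center}

We return to the original coordinates. The separation of the sheets is measured by the nondecreasing function
\[
V(\rho)=\inf_\psi\int_{\bC_\rho}|y-\psi(x)|^2\,d\|T\|,
\]
where $\psi$ ranges over all Borel maps $B_\rho\to Y$.

\begin{prop}[Centered minimal graph]\label{P:center}
Under Assumptions \ref{A:main} and \ref{A:par}, there is a minimal $\varphi':\bar B_{r-\delta}\to Y$ such that
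\begin{align}
\|\varphi'-\varphi\|_{C^{3,1/2}}&\le\cE^{1/4},\label{E:c1}\\
\int_{B_{r-\delta}}|T_x(y-\varphi'(x))|\,dx&\le\cE^{1/2+\gamma},\label{E:c2}\\
\int_{\bC_\rho}|y-\varphi'(x)|^2\,d\|T\|&\le C_1V(\rho)+\cE^{1+\gamma}\qquad(\rho\le r-\delta).\label{E:c3}
\end{align}
\end{prop}

\begin{proof}
We write $\lesssim$ for an inequality up to a factor $C\delta^{-C}$. Let $w=y-\varphi(x)$, and let $\tau$ be the distance of $\vec T$ from the unit tangent $m$-vector of the graph of $\varphi$ at $x$. By Proposition \ref{P:higher}, over $B_{r-\delta/4}$,
\[
\sup|w|^2+\int(|w|^2+\tau^2)\,d\|T\|\lesssim\cE .
\]

\emph{Step 1: the equation of the average.} Put $\bar w=Q^{-1}T_x(w)$. Where $\tau\le c$, the tangent plane is the graph of $D\varphi+L$ with $|L|\le C\tau$. The rest of the current has mass $\lesssim\cE$. Since $\partial T=0$, the measure $QD\bar w$ equals $x_\#(LJ\|T\|\res\{\tau\le c\})$ up to a measure of mass $\lesssim\cE$. In particular $\|\bar w\|_{BV}\lesssim\cE^{1/2}$.

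Let $\mathcal A(x,y,L)$ be the area integrand of graphs. Test the stationarity of $T$ with the vertical field $\eta(x)$. Where $\tau\le c$, the integrand is
\[
D_{y,L}\mathcal A(x,\varphi+w,D\varphi+L)[\eta,D\eta]\,J .
\]
Expand it in $(w,L)$. The term of order zero integrates to zero over the whole current, because $x_\#(J\|T\|)=Q\,dx$ and $\varphi$ is minimal. The linear term gives $Q\cB_\varphi(\bar w,\eta)$. Hence
\[
|\cB_\varphi(\bar w,\eta)|\lesssim\cE\|\eta\|_{C^1}\qquad\text{for }\eta\in C^1_c(B_{r-\delta/4};Y).
\]

\emph{Step 2: the correction.} Let $v_0$ be the mollification of $\bar w$ at scale $\ell=\cE^{1/20}\ll\delta$. The mass of $T$ over a ball of radius $\ell$ is at most $C\ell^m$. Thus, on $B=B_{r-\delta/2}$,
\[
\|v_0\|_{C^4}\lesssim\ell^{-4}\cE^{1/2}=\cE^{0.3},\qquad
\|v_0-\bar w\|_{L^1}\lesssim\ell\,\cE^{1/2}=\cE^{0.55}.
\]
Let $\eta\in C^1(\bar B)$ vanish on $\partial B$, and extend it by zero. The coefficients of $\cB_\varphi$ are Lipschitz, so moving the mollifier from $\bar w$ to $\eta$ costs $C\ell\|\bar w\|_{BV}\|\eta\|_{C^1}$. Therefore $|\cB_\varphi(v_0,\eta)|\lesssim\cE^{0.55}\|\eta\|_{C^1}$.

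Let $\varphi'$ be the minimal map on $B$ with the boundary values of $\varphi+v_0$. By Lemma \ref{L:graphs}(i), $\|\varphi'-\varphi\|_{C^{3,1/2}}\lesssim\cE^{0.3}$, which gives \eqref{E:c1}. Subtracting the two minimal surface systems,
\[
|\cB_\varphi(\varphi'-\varphi,\eta)|\lesssim\cE^{0.6}\|\eta\|_{C^1}.
\]
The map $v=\varphi'-\varphi-v_0$ vanishes on $\partial B$. Lemma \ref{L:graphs}(iii) with $f=v/|v|$ (and $f=0$ where $v=0$) gives $\|v\|_{L^1}\lesssim\cE^{0.55}$. Thus
\begin{equation}\label{E:c4}
\int_B|T_x(y-\varphi'(x))|\,dx\lesssim\cE^{0.55},
\end{equation}
which gives \eqref{E:c2}. Also $\|\varphi'-\varphi\|_{L^1(B)}\lesssim\cE^{1/2}$, so Lemma \ref{L:graphs}(ii) yields $|\varphi'-\varphi|\lesssim\cE^{1/2}$ on $B_{r-\delta}$.

\emph{Step 3: comparison with $V$.} In the definition of $V(\rho)$ we may project $\psi(x)$ onto the ball of center $\varphi(x)$ and radius $\sup|w|$. Then $\eta=\varphi'-\psi$ satisfies $|\eta|\lesssim\cE^{1/2}$. Let $X$ and $X'$ be the integrals of $|\eta|^2$ and $|y-\psi|^2$ over $\bC_\rho$ with respect to $\|T\|$. We have
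\[
Q\int_{B_\rho}|\eta|^2\,dx=\int_{\bC_\rho}\eta\cdot(y-\psi)J\,d\|T\|-\int_{B_\rho}\eta\cdot T_x(y-\varphi')\,dx .
\]
Since $J\ge\frac12$ outside a set of mass $\lesssim\cE$, it follows from \eqref{E:c4} that
\[
X\le2\sqrt{XX'}+C\delta^{-C}\cE^{1.05}.
\]
So $X\le CX'+C\delta^{-C}\cE^{1.05}$, and \eqref{E:c3} follows.
\end{proof}

\section{Frequency function and unique continuation}\label{S:freq}

\subsection{The frequency function}

We work in the normal chart, under Assumptions \ref{A:main} and \ref{A:par}. Let $\mu$ be the restriction of $J\|S\|$ to the good points. Write $\sL(v)=v^i\sL_i$ and $|\sL|_a^2=a^{ij}\sL_i\cdot\sL_j$.

\begin{lemma}\label{L:identities}
For $f\in C^1_c(B_{r-\delta})$ and $\xi\in C^1_c(B_{r-\delta};\R^m)$, the following hold up to errors bounded by $C\cE^{1+\gamma}$ times the $C^1$ norm of the test function:
\begin{align}
\int\bigl(|y|^2\dv\xi+2y\cdot\sL(\xi)\bigr)\,d\mu&=O\Bigl(\kappa\int|\xi||y|^2d\mu\Bigr),\label{E:i1}\\
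\int\bigl(f|\sL|_a^2+y\cdot\sL(a\nabla f)\bigr)\,d\mu&=O\Bigl(\kappa\int|f||y|^2d\mu\Bigr),\label{E:i2}\\
\int\bigl(\tfrac12|\sL|_a^2\dv\xi-a^{ij}\sL_j\cdot\sL(\partial_i\xi)\bigr)\,d\mu&=O\Bigl(\kappa\int\bigl(|\xi||\sL|^2+(|\xi|+|D\xi|)|y|^2\bigr)d\mu\Bigr).\label{E:i3}
\end{align}
\end{lemma}

\begin{proof}
The first identity is $\partial S(|y|^2\iota_\xi dx)=0$. For the others, vary $\int\mathcal L\,d\|S\|$ along a field $(\xi(x),\eta(x,y))$. At good points the variation, per unit of $\mu$, is
\[
F\dv\xi+D_xF\,\xi+D_yF\,\eta+D_LF:(D_x\eta+D_y\eta\,L-LD\xi).
\]
Take first $(0,fy)$, which changes $\sL_i$ at the rate $f\sL_i+y\,\partial_if$. Then take $(\xi,-\xi^kb_ky)$, which changes $\sL_i$ at the rate $-\sL(\partial_i\xi)+O(\kappa|\xi|(|y|+|L|))$. Now insert \eqref{E:F}. In all three identities, Proposition \ref{P:higher} bounds the contributions of the bad points and of the remainder $R$.
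\end{proof}

\begin{defi}
With $\phi=(1-|x|^2/\rho^2)_+$ and $\lambda=ax\cdot x/|x|^2$, put
\begin{align*}
\bH(\rho)&=\int\phi^2\lambda|y|^2\,d\mu,& \bD(\rho)&=\int\phi^3|\sL|_a^2\,d\mu,\\
\mathbf A(\rho)&=\int\phi^2\,y\cdot\sL(ax)\,d\mu,& \mathbf K(\rho)&=\int\phi^2\lambda^{-1}|\sL(ax)|^2\,d\mu .
\end{align*}
The \emph{frequency} is $\bI=\rho^2\bD/(6\bH)$.
\end{defi}

By the Cauchy--Schwarz inequality, $\mathbf A^2\le\bH\mathbf K$.

\begin{lemma}[Frequency estimate]\label{L:freq}
Suppose that $a(0)=I$, $\rho<r-\delta$ and $\bH(\rho)\ge\cE^{1+\gamma}$. With $\epsilon(\rho)=\kappa\rho+\cE^{1+\gamma}/\bH(\rho)$,
\begin{equation}\label{E:freq}
\frac{\rho\bH'}{\bH}=m+2\bI+O(\epsilon),\qquad
\rho\bI'=2\,\frac{\bH\mathbf K-\mathbf A^2}{\bH^2}+O\bigl(\epsilon(1+\bI)\bigr).
\end{equation}
\end{lemma}

\begin{proof}
The field $Z=ax/\lambda$ is $C^1$ and satisfies $Z\cdot x=|x|^2$ and $DZ=I+O(\kappa|x|)$. Use $\xi=\phi^2ax$ in \eqref{E:i1}, $f=\phi^3$ in \eqref{E:i2}, and $\xi=\phi^3Z$ in \eqref{E:i3}. The results are
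\begin{align*}
\rho\bH'&=m\bH+2\mathbf A+O(\epsilon\bH),\\
\rho^2\bD&=6\mathbf A+O(\epsilon\bH),\\
\rho^3\bD'&=(m-2)\rho^2\bD+12\mathbf K+O\bigl(\epsilon(\bH+\rho^2\bD)\bigr).
\end{align*}
Hence $\bI=\mathbf A/\bH+O(\epsilon)$ and $\rho\bI'=2\mathbf K/\bH-2\bI\mathbf A/\bH+O(\epsilon(1+\bI))$.
\end{proof}

\subsection{Points of infinite order}

\begin{defi}\label{D:dev}
A submanifold $M$ is \emph{admissible} for $\bB_r(q)$ if $M\cap\bB_r(q)$ is minimal and $M$ is the graph of an entire $C^2$ map $\varphi$ over an affine $m$-plane, with $|D\varphi|\le1/100$ and $|D^2\varphi|\le1/r$. Put
\[
\Dev(q,r)=\inf\Bigl\{\int_{\bB_r(q)}\operatorname{dist}(\cdot,M)^2\,d\|T\|:\ M\text{ admissible}\Bigr\}.
\]
\end{defi}

This number is finite, since a plane missing the ball is admissible. It does not increase when the ball is replaced by a ball contained in it. We write $O(r^\infty)$ for a quantity which is $O(r^n)$ for every $n$.

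\begin{thm}[Unique continuation]\label{T:UC}
If $q\in\spt T$ and $\Dev(q,r)=O(r^\infty)$ as $r\to0$, then $q$ is regular.
\end{thm}

\begin{proof}
\emph{Step 1: coordinates.} Let $q=0$, and choose admissible graphs $M_r$ for which the integral in Definition \ref{D:dev} is $O(r^\infty)$. By the lower mass bound, $\spt T\cap\bB_{r/2}$ is within $O(r^\infty)$ of $M_r$.

The projection of $T\res\bB_{r/2}$ to the base plane of $M_r$ has constant multiplicity on the disc of radius $r/4$ about the image of $0$. This multiplicity is not zero. Otherwise the vertical homotopy onto $M_r$ would fill a suitable slice of $T$ with mass $o(r^m)$, against minimality and the lower mass bound. So $M_r\cap\bB_{r/5}$ is within $O(r^\infty)$ of $\spt T$.

It follows that $M_r$ and $M_{r/2}$ are $O(r^\infty)$-close near $0$. By the bound on the second derivatives, so are their tangent planes at the points nearest to $0$. These planes therefore converge to a plane $\pi$. In $\bB_{tr}$ the graph $M_r$ is within $Ct^2r$ of its tangent plane. Letting $r\to0$ and then $t\to0$, we see that $\spt T\cap\bB_\rho$ is within $o(\rho)$ of $\pi$.

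Choose linear coordinates with $G(0)=I$ and $\pi=\R^m\times\{0\}$. The projection to $\pi$ has nonzero multiplicity for the same reason as above, and we orient $\pi$ so that it is positive. Using $M_{Cr}$ in the definition of $V(r)$, we get
\begin{equation}\label{E:flat}
V(r)=O(r^\infty).
\end{equation}
Put $W=2C_1V$, with $C_1$ from \eqref{E:c3}. After a dilation, Assumption \ref{A:main} holds with $r_0=1$, with arbitrarily small $\kappa$ and $\cE_0$, and with the map $\varphi_0$ given by Lemma \ref{L:graphs}(i) for zero boundary values. We may also assume that $W(\rho)\le\cE_0\rho^{4/c_0}$ for $\rho\le1$.

\emph{Step 2: a sequence of minimal graphs.} Fix $\theta>1$ with $\theta^2=1+\gamma/2$, and define
\[
\cE_j=\cE_0^{\theta^j},\qquad \delta_j=\cE_j^{c_0},\qquad
r_{j+1}=\sup\{\rho\le r_j-\delta_j:\ W(\rho)\le\cE_{j+1}\}.
\]
By induction $r_j\ge\cE_j^{c_0/4}$. Suppose that Assumption \ref{A:main} holds for $(r_j,\varphi_j,\cE_j,\delta_j)$. Proposition \ref{P:center} gives a minimal $\varphi_{j+1}$ with
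\begin{equation}\label{E:chain}
\int_{\bC_\rho}|y-\varphi_{j+1}|^2\,d\|T\|\le\tfrac12W(\rho)+\cE_j^{1+\gamma}\qquad(\rho\le r_j-\delta_j).
\end{equation}
So the assumption holds at step $j+1$. The norms of the $\varphi_j$ stay small, since $\sum\cE_j^{1/4}$ is small.

If $r_j\to r_\infty>0$, the $\varphi_j$ converge on $B_{r_\infty}$ to a minimal map. Its graph contains the support over that ball, and equals it because $Q\ge1$. Then $0$ is regular. We show that the other case, $r_j\to0$, is impossible.

In that case, over $B_{r_j/2}$ the graph of $\varphi_j$ is within $o(r_j)$ of the support, hence of $\pi$. As $D^2\varphi_j$ is bounded, $\varphi_j(0)$ and $D\varphi_j(0)$ tend to zero. Summing \eqref{E:c1} gives
\begin{equation}\label{E:origin}
|\varphi_{j+1}(0)|+|D\varphi_{j+1}(0)|\le C\cE_j^{1/4}.
\end{equation}

\emph{Step 3: comparison of consecutive steps.} Put
\[
\Lambda_j=\log(1/\cE_j),\qquad \tau_j=\log(r_j/r_{j+1}).
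\]
We claim that there is a summable sequence $\epsilon_j$ such that, for large $j$,
\begin{equation}\label{E:claim}
\tau_j\ge1/\Lambda_j\quad\Longrightarrow\quad\tau_{j+1}\ge\theta(1-\epsilon_j)\tau_j .
\end{equation}
Assume $\tau_j\ge1/\Lambda_j$. Then $r_{j+1}<r_j-\delta_j$, and so
\begin{equation}\label{E:lower}
W(\rho)>\cE_{j+1}\qquad\text{for }\rho>r_{j+1}.
\end{equation}
By \eqref{E:chain}, we can use the normal chart of $\varphi_{j+1}$ with $r=r_j-\delta_j$, $\cE=\cE_j$ and $\delta=\delta_j$. By \eqref{E:origin}, a linear change of the variable $x$ of size $O(\cE_j^{1/4})$ makes $\mathsf g(0)=I$, hence $a(0)=I$.

Let $\eta=\Lambda_j^{-3}$. The margin $\delta_j$, the size of this linear change, and the difference between the old and new coordinates $x$ on the support are all $o(\eta r_{j+2})$, because $r_{j+2}\ge\cE_j^{c_0/2}$. Put $\rho_0=e^{-\eta}r_j$ and $\rho_1=e^{\eta}r_{j+1}$. From \eqref{E:chain} and \eqref{E:lower},
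\[
\bH(\rho_0)\le C\cE_j,\qquad \bH(\rho_1)\ge c\eta^2\cE_{j+1},\qquad \bH(e^{-\eta}r_{j+2})\le C_2\cE_{j+2}.
\]
For the second bound, note that $\phi\ge c\eta$ on a ball of radius $e^{\eta/2}r_{j+1}$, and that the bad points contribute at most $C\cE_j^{1+\gamma}$.

The function $\bH$ is continuous and nondecreasing. Choose $\rho_2\in[e^{-\eta}r_{j+2},\rho_1)$ with $\bH(\rho_2)=C_2\cE_{j+2}$. On $[\rho_2,\rho_0]$, Lemma \ref{L:freq} applies with $\epsilon(\rho)\le\rho+C\cE_j^{\gamma/2}$. Thus
\[
\int_{\rho_2}^{\rho_0}\epsilon(\rho)\,\frac{d\rho}\rho\le r_j-r_{j+2}+\eta+C\Lambda_j\cE_j^{\gamma/2}=:\epsilon_j',
\]
and $\sum\epsilon_j'<\infty$. By \eqref{E:freq}, the values of $m+2\bI$ on $[\rho_2,\rho_1]$ are at most $e^{C\epsilon_j'}$ times its values on $[\rho_1,\rho_0]$. Integrating the first formula of \eqref{E:freq} over these two intervals, we obtain
\[
\frac{\Lambda_{j+2}-\Lambda_{j+1}-C\log\Lambda_j}{\tau_{j+1}+2\eta}
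\le e^{C\epsilon_j'}\,\frac{\Lambda_{j+1}-\Lambda_j+C\log\Lambda_j}{\tau_j-2\eta}.
\]
Since $\Lambda_{j+1}=\theta\Lambda_j$ and $\eta\le\Lambda_j^{-2}\tau_j$, this is \eqref{E:claim} with $\epsilon_j=C(\epsilon_j'+\Lambda_j^{-1}\log\Lambda_j)$.

\emph{Step 4: conclusion.} We have $\sum\tau_j=\infty$ and $\sum1/\Lambda_j<\infty$. Hence $\tau_j\ge1/\Lambda_j$ for some arbitrarily large $j$. From such an index on, \eqref{E:claim} applies at every step, and gives $\tau_j\ge c\Lambda_{j+1}$ with $c>0$ independent of $j$. Thus $r_{j+1}\le\cE_{j+1}^{c}$. By \eqref{E:lower},
\[
W(2r_{j+1})>r_{j+1}^{1/c}
\]
for all large $j$. This contradicts \eqref{E:flat}.
\end{proof}

\section{Blow-up argument}\label{S:blowup}

\begin{assump}[Contradiction assumption]\label{A:contra}
There are exponents $m-2<s<s_1$ and a nonzero finite measure $\sigma$, with compact support $Z\subset\Sing(T)$, such that $\sigma(\bB_r(q))\le r^{s_1}$ for small $r$. On $Z$, the density $\Theta$ is continuous and $\Theta(\cdot,r)\to\Theta$ uniformly.
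\end{assump}

If Theorem \ref{T:main} fails, this can be arranged by Frostman's lemma in compact metric spaces \cite[Theorem 8.17]{Mat} and the theorems of Egorov and Lusin.

For $q\in Z$ put $\Xi(q,r)=r^{-s}\sigma(\bB_{r/100}(q))$, so that $0<\Xi(q,r)\le r^{s_1-s}$. Call $\bB_r(q)$ \emph{saturated} if
\[
\Xi(q',\rho)\le2\,\Xi(q,r)\qquad\text{whenever }q'\in Z\text{ and }\bB_\rho(q')\subset\bB_r(q).
\]
Every small ball centered on $Z$ contains a saturated ball with no smaller value of $\Xi$: take one which nearly maximizes $\Xi$.

Given a saturated ball, restrict $\sigma$ to $\bB_{r/100}(q)$, dilate by $1/r$ about $q$, and normalize. The resulting probability measure gives mass at most $C\rho^s$ to every ball of radius $\rho$. In particular, no weak limit of such measures is supported in an affine subspace of dimension $m-2$.

\begin{prop}[Decay in saturated balls]\label{P:decay}
Under Assumption \ref{A:contra}, for each $\vartheta>0$, all sufficiently small saturated balls satisfy $\Dev(q,r/10)\le\vartheta\Dev(q,r)$.
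\end{prop}

\begin{proof}[Proof of Theorem \ref{T:main}]
Suppose that Assumption \ref{A:contra} holds. We construct nested saturated balls $\bB_{r_n}(q_n)$, starting from any small one. Since $Z$ is doubling, there is $q'\in Z\cap\bB_{r_n/100}(q_n)$ with $\Xi(q',r_n/20)\ge c\,\Xi(q_n,r_n)$. Let the next ball be a saturated ball in $\bB_{r_n/20}(q')\subset\bB_{r_n/10}(q_n)$ with no smaller value of $\Xi$. Then
\[
r_n^{s_1-s}\ge\Xi(q_n,r_n)\ge c^n\,\Xi(q_0,r_0),
\]
so $r_n$ decays at most exponentially in $n$. On the other hand, by Proposition \ref{P:decay}, $\Dev(q_n,r_n)$ decays faster than every exponential.

The centers converge to some $q\in Z$, and $\bB_{r_n/2}(q)\subset\bB_{r_n}(q_n)$. For $r_{n+1}/2\le r\le r_n/2$ we therefore have $\Dev(q,r)\le\Dev(q_n,r_n)$. Hence $\Dev(q,r)=O(r^\infty)$. By Theorem \ref{T:UC} the point $q$ is regular, a contradiction.
\end{proof}

\begin{proof}[Proof of Proposition \ref{P:decay}]
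Suppose that there are saturated balls with $r_k\to0$ and $\Dev(q_k,r_k/10)>\vartheta\Dev(q_k,r_k)$. We may assume that $q_k\to q_*$. Normalize the scalar product so that $G(q_*)=I$; this distorts balls by less than one percent. Let $T_k$ and $\sigma_k$ be the dilated currents and the associated probability measures, rotated as in Lemma \ref{L:compact}. We pass to subsequences freely.

\emph{Step 1: the limit is a plane.} By Assumption \ref{A:contra}, the limit of $T_k$ has mass ratio $\Theta(q_*)$ at all radii about the origin and about every point in the support of $\lim\sigma_k$. By the monotonicity formula it is a cone about each of these points. They span a space of dimension at least $m-1$, along which the limit is invariant. So the limit is the product of $\R^{m-1}$ with finitely many rays. Being minimizing, it is a plane with an integer multiplicity $Q=\Theta(q_*)$. We take this plane as $\R^m\times\{0\}$.

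\emph{Step 2: the first blow-up.} Let $\cE_k=r_k^{-m-2}\Dev(q_k,r_k)$. It is positive, and it tends to zero, as one sees by cutting off a graph from Lemma \ref{L:graphs}(i) with zero boundary values.

Choose admissible graphs realizing $\cE_k$ up to a factor $2$. They approach the supports, and hence the plane, in compact subsets of the unit ball. By interpolation and Lemma \ref{L:graphs}(iv), over $B_{9/10}$ they are graphs tending to zero in $C^{3,1/2}$. So Assumption \ref{A:main} holds with $r=9/10$, $\delta=1/20$, $\cE=C\cE_k$ and $\kappa=\kappa_k\to0$.

Let $\varphi_k'$ be given by Proposition \ref{P:center}. A cutoff of it is admissible for the ball of radius $1/10$. Thus
\[
\int_{\bC_{17/20}}|y-\varphi_k'|^2\,d\|T_k\|\le C\cE_k,\qquad
\int_{\bC_{1/8}}|y-\varphi_k'|^2\,d\|T_k\|\ge c\,\cE_k .
\]
Let $S_k$ be $T_k$ in the normal chart of $\varphi_k'$, and transport $\sigma_k$ to this chart. Proposition \ref{P:higher} gives $h_k^2+\bE(S_k,B_{3/4})\le C\cE_k$. Since $\kappa_k\to0$, estimate \eqref{E:c2} becomes
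\begin{equation}\label{E:avg}
\Bigl|\int\zeta(x)\,y\,d\|S_k\|\Bigr|\le o(\cE_k^{1/2})\|\zeta\|_{C^1}\qquad(\zeta\in C_c^1(B_{3/4})).
\end{equation}

Consider the Gram matrix of the $m+1$ vectors $y,\sL_1,\dots,\sL_m$. Multiply it by $\mu_k/\cE_k$ and push it to $B_{3/4}$. These measures converge weakly to a measure with values in positive semidefinite matrices,
\[
\Gam=\begin{pmatrix}\mathsf h&\mathsf j^{\mathsf T}\\ \mathsf j&\mathsf t\end{pmatrix},
\]
and $\mathsf h(\bar B_{1/7})>0$. By Lemma \ref{L:identities},
\begin{equation}\label{E:limit}
D\mathsf h=2\mathsf j,\qquad \dv\mathsf j=\operatorname{tr}\mathsf t,\qquad
\dv\bigl((\operatorname{tr}\mathsf t)I-2\mathsf t\bigr)=0 .
\end{equation}
The quantities $\bH,\bD,\mathbf A,\mathbf K$ are integrals against $\Gam$. We define them about any center $z$, with $a=I$. The proof of Lemma \ref{L:freq} gives \eqref{E:freq} with $\epsilon=0$. For $|z|\le1/50$ we have $\bH(z,1/2)>0$. Hence $\bH(z,\rho)>0$ for all $\rho\le1/2$, and $\bI(z,\rho)$ is nondecreasing in $\rho$.

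\emph{Step 3: the singular points persist.} By the Vitali covering theorem and the bound $\sigma_k(\bB_\rho)\le C\rho^s$, there is a set $Z_k\subset\spt\sigma_k$ with $\sigma_k(Z_k)\ge\frac12$ such that
\begin{equation}\label{E:morrey}
\int_{\bB_\rho(q)}\be\,d\|S_k\|\le C\cE_k\rho^s\qquad(q\in Z_k,\ \rho\le1/4).
\end{equation}
Fix $q=(x_q,y_q)\in Z_k$ and a small constant $\epsilon_0$. For $\rho_i=2^{-i}$, $i\ge3$, put
\[
E_i=\rho_i^{-m}\bE(S_k,B_{\rho_i}(x_q)),\qquad
\mathfrak m_i=\frac1{|B_{\rho_i}|}\int_{B_{\rho_i}(x_q)}(S_k)_x(|y-y_q|)\,dx .
\]
Let $i_*\le\infty$ be the first index with $E_i>\epsilon_0$. It tends to infinity with $k$, uniformly in $q$.

For $i<i_*$, the mass over $B_{\rho_i}(x_q)$ is at most $(Q\omega_m+\epsilon_0)\rho_i^m$. The density at $q$ is $Q+o(1)$, so for large $k$ the mass in $\bB_{\rho_i}(q)$ is at least $(Q\omega_m-\epsilon_0)\rho_i^m$. By the lower mass bound, the support over $B_{\rho_{i+1}}(x_q)$ then lies in $\bB_{2\rho_i}(q)$. Together with \eqref{E:morrey}, this gives, for finite $i$ with $4\le i\le i_*$,
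\[
|\mathfrak m_i|\le C\rho_i,\qquad \rho_iE_i^{1/2}\le C\cE_k^{1/2}\rho_i^\alpha,\qquad \alpha=\tfrac12(s-m+2)>0 .
\]
By Lemma \ref{L:slices}(ii) and the Poincar\'e inequality, $|\mathfrak m_i-\mathfrak m_{i+1}|\le C\rho_iE_i^{1/2}$ for $i<i_*$. If $i_*=\infty$, then $\mathfrak m_i\to0$. If $i_*<\infty$, then $|\mathfrak m_{i_*}|\le C\rho_{i_*}E_{i_*}^{1/2}$, since $E_{i_*}>\epsilon_0$. In both cases summation gives $|\mathfrak m_i|\le C\cE_k^{1/2}\rho_i^\alpha$.

Now fix $i$ and let $k\to\infty$. Testing \eqref{E:avg} with a bump on $B_{\rho_i}(x_q)$ shows that $|y_q|\le(C\rho_i^\alpha+o(1))\cE_k^{1/2}$. Since $|y|\le C\cE_k^{1/2}$, the integral of $|y|^2$ over $B_{\rho_i}(x_q)\times Y$ is at most $(C\rho_i^{m+\alpha}+o(1))\cE_k$.

Let $\sigma_\infty$ be a weak limit of $x_\#(\sigma_k\res Z_k)$. It is nonzero and supported in $\bar B_{1/50}$. It satisfies $\sigma_\infty(B_\rho(z))\le C\rho^s$, because $h_k\to0$. At every point $z$ of its support we have shown that $\mathsf h(B_\rho(z))\le C\rho^{m+\alpha}$. By the first formula of \eqref{E:freq},
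\[
\bI(z,0+)\ge\alpha/2\qquad(z\in\spt\sigma_\infty).
\]

\emph{Step 4: the second blow-up.} Restrict $\sigma_\infty$ to a compact set of positive measure on which $\bI(\cdot,0+)$ is continuous and $\bI(\cdot,\rho)$ converges uniformly to it. Choose balls $B_{t_l}(z_l)$, with $t_l\to0$ and $z_l\to z_*$, which are saturated for this measure and for an exponent in $(m-2,s)$.

Dilate $\Gam$ by $1/t_l$ about $z_l$, as the Gram matrix of $(y/t_l,\sL)$, and normalize so that $\bH(0,1)=1$. The frequency bound makes these measures locally bounded. A limit, still called $\Gam$, is nonzero and solves \eqref{E:limit} in $\R^m$. Its frequency equals $\beta=\bI(z_*,0+)>0$ at all radii about the origin and about every point $z$ of a set spanning at least $m-1$ dimensions.

About each such center, \eqref{E:freq} gives $\bH\mathbf K=\mathbf A^2$, and $\mathbf A=\beta\bH$. Hence $\mathbf K-2\beta\mathbf A+\beta^2\bH=0$. As $\Gam$ is positive semidefinite, this means that
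\[
\Gam\,(-\beta,\,x-z)=0 .
\]
Subtracting these relations and rotating, we get $\Gam\,(0,e_i)=0$ for $i\ge2$. So $\mathsf t=\mathsf t_{11}e_1\otimes e_1$ and $\mathsf j=\mathsf j_1e_1$. The last equation in \eqref{E:limit} says that $\mathsf t_{11}$ is constant. The relation for $z=0$ gives $\beta^2\mathsf h=x_1^2\mathsf t_{11}$. Since $\Gam\ne0$ and $\Delta\mathsf h=2\mathsf t_{11}$, we find $\beta=1$. Thus $\Gam$ is a positive multiple of $(x_1,e_1)\otimes(x_1,e_1)\,dx$.

For each $l$ choose $k$ very large, and dilate $S_k$ by $1/t_l$ about $(z_l,0)$. We obtain a sequence of currents $S$ and numbers $\varepsilon\to0$, whose index we omit, with the following properties over $B_5$.
\begin{enumerate}[\upshape(a)]
\item The Gram matrix of $y,L_1,\dots,L_m$, multiplied by $\mu/\varepsilon$, projects to measures converging to $(x_1,e_1)\otimes(x_1,e_1)\,dx$.
\item $\int\be^{p/2}\,d\|S\|=o(\varepsilon)$, and \eqref{E:avg} holds with $\varepsilon$ in place of $\cE_k$.
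\item Inequality \eqref{E:QM} holds with $\kappa\to0$ and $\kappa h^2=o(\varepsilon)$.
\end{enumerate}
By (a), (b) and \eqref{E:mean}, we have $|y|\le C\sqrt\varepsilon$ over $B_4$. They also give
\begin{equation}\label{E:energy}
\bE(S,B_\rho)=\tfrac12\varepsilon|B_\rho|+o(\varepsilon)\qquad\text{uniformly for }\rho\le4 .
\end{equation}

\emph{Step 5: a better competitor.} By (a),
\[
\int_{\bC_4}|x_1L-y\otimes e_1|^2\,d\mu=o(\varepsilon).
\]
Fix $t>0$ and let $v=y/|x_1|$. Over each of the convex sets $B_4\cap\{\pm x_1>t\}$ we get $\int|\nabla^Sv|\,d\|S\|=o(\sqrt\varepsilon)$; the bad points contribute $o(\varepsilon)$ by (b). Apply Lemma \ref{L:slices}(i) and (iii) on these two sets, choosing the reference slices at points with $|x_1|\ge1$. Then let $t\to0$ slowly. The slab $|x_1|\le t$ is negligible because $|y|\le C\sqrt\varepsilon$. We obtain vectors $a_i^\pm$ of length at most $C\sqrt\varepsilon$ such that
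\[
\int_{B_4}\F(S_x-u(x))\,dx=o(\sqrt\varepsilon),\qquad
u=\sum_{i=1}^Q\cur{u_i},\qquad u_i(x)=|x_1|\,a_i^\pm\ \text{ for }\pm x_1\ge0 .
\]
Test this with $|y|^2$ and with linear functions of $y$. By (a) and (b),
\[
\sum_i|a_i^\pm|^2=\varepsilon+o(\varepsilon),\qquad \Bigl|\sum_ia_i^\pm\Bigr|=o(\sqrt\varepsilon).
\]
Choose $i$ with $|a_i^+|\ge c\sqrt\varepsilon$. Since $\sum_j(a_i^++a_j^-)=Qa_i^++o(\sqrt\varepsilon)$, we can relabel so that $b=a_1^++a_1^-$ has length at least $c\sqrt\varepsilon$.

Fix a nonnegative $\zeta\in C_c^\infty(B_1)$ with $\zeta(0)>0$. Let $u'$ be obtained from $u$ by replacing $u_1$ with $u_1+t\zeta b$. This changes the Dirichlet integral by
\[
-2t|b|^2\int_{\{x_1=0\}}\zeta+t^2|b|^2\int|D\zeta|^2,
\]
which is at most $-c\varepsilon$ for a small fixed $t>0$. Expanding the area of each sheet, we get
\[
\bE(\bG_{u'},B_\rho)\le\tfrac12\varepsilon|B_\rho|-c\varepsilon+o(\varepsilon)\qquad(1\le\rho\le2).
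\]
The maps $u$ and $u'$ take values in the span of the $2Q$ vectors $a_i^\pm$, so Lemma \ref{L:glue} applies. By (c), the same upper bound then holds for $\bE(S,B_\rho)$, for some $\rho\in[1,2]$. This contradicts \eqref{E:energy}.
\end{proof}

\begin{thebibliography}{99}
\bibitem{Alm} F. J. Almgren, Jr., \emph{Almgren's big regularity paper}, World Scientific, 2000.
\bibitem{ADS} L. Ambrosio, C. De Lellis, T. Schmidt, Partial regularity for mass-minimizing currents in Hilbert spaces, \emph{J. Reine Angew. Math.} 734 (2018).
\bibitem{AK} L. Ambrosio, B. Kirchheim, Currents in metric spaces, \emph{Acta Math.} 185 (2000).
\bibitem{BB} A. Bj\"orn, J. Bj\"orn, \emph{Nonlinear potential theory on metric spaces}, European Mathematical Society, 2011.
\bibitem{BD} C. Brena, S. Decio, Unique continuation for area minimizing currents, preprint.
\bibitem{BDF} C. Brena, C. De Lellis, F. Franceschini, $C^\infty$ rectifiability of stationary varifolds, preprint.
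\bibitem{DS1} C. De Lellis, E. Spadaro, $Q$-valued functions revisited, \emph{Mem. Amer. Math. Soc.} 211 (2011).
\bibitem{DS2} C. De Lellis, E. Spadaro, Multiple valued functions and integral currents, \emph{Ann. Sc. Norm. Super. Pisa} 14 (2015).
\bibitem{DS3} C. De Lellis, E. Spadaro, Regularity of area minimizing currents I: gradient $L^p$ estimates, \emph{Geom. Funct. Anal.} 24 (2014).
\bibitem{DS4} C. De Lellis, E. Spadaro, Regularity of area minimizing currents II: center manifold, \emph{Ann. of Math.} 183 (2016).
\bibitem{DS5} C. De Lellis, E. Spadaro, Regularity of area minimizing currents III: blow-up, \emph{Ann. of Math.} 183 (2016).
\bibitem{DZ} T. De Pauw, R. Z\"ust, Partial regularity of almost minimizing rectifiable $G$ chains in Hilbert space, \emph{Amer. J. Math.} 141 (2019).
\bibitem{GL} N. Garofalo, F.-H. Lin, Monotonicity properties of variational integrals, $A_p$ weights and unique continuation, \emph{Indiana Univ. Math. J.} 35 (1986).
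\bibitem{GG} M. Giaquinta, E. Giusti, Quasi-minima, \emph{Ann. Inst. H. Poincar\'e Anal. Non Lin\'eaire} 1 (1984).
\bibitem{GT} D. Gilbarg, N. Trudinger, \emph{Elliptic partial differential equations of second order}, 2nd ed., Springer, 1983.
\bibitem{KW} B. Krummel, N. Wickramasekera, Analysis of singularities of area minimizing currents, Part I, arXiv:2304.10653.
\bibitem{Ku} I. Kukavica, Quantitative uniqueness and vortex degree estimates for solutions of the Ginzburg--Landau equation, \emph{Electron. J. Differential Equations} (2000).
\bibitem{Mat} P. Mattila, \emph{Geometry of sets and measures in Euclidean spaces}, Cambridge University Press, 1995.
\bibitem{NR} S. Nardulli, R. Resende, Interior regularity of area minimizing currents within a $C^{2,\alpha}$-submanifold, arXiv:2404.17407.
\bibitem{OA} OpenAI, \emph{Almost-everywhere regularity of stationary integral varifolds} and \emph{A codimension-one bound for the singular set of a stationary integral varifold}, preprints, 2026, github.com/openai/math.
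\bibitem{Sim} L. Simon, \emph{Lectures on geometric measure theory}, Australian National University, 1983.
\bibitem{Song} A. Song, Spherical volume and spherical Plateau problem, preprint.
\bibitem{Wen} S. Wenger, Flat convergence for integral currents in metric spaces, \emph{Calc. Var. Partial Differential Equations} 28 (2007).
\end{thebibliography}

\end{document}
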